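\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\G{\mathbb G_m}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\U{\mathcal U}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\D{\mathcal D}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Moduli of K-semistable pairs at angle zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

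\begin{abstract}
We describe the moduli space of boundary polarized Calabi--Yau pairs in every dimension. After normalization it is a projective variety with ample Hodge bundle. Two pairs give the same point exactly when they are related by test configurations and by twists with numerically trivial line bundles on their source. Where the source has irregularity zero, the points are S-equivalence classes. The twists cannot be omitted for hypersurfaces of degree $n+1$ in $\P^n$ when $n\geq3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a Fano manifold and $D$ a smooth anti-canonical divisor. The K-stability of $(X,D)$ depends on a cone angle $2\pi\beta$ \cite{Do}. Sun \cite{Su} showed that the pair is unstable for $\beta<0$. He also showed that it is strictly semistable for $\beta=0$, where the deformation to the normal cone of $D$ has zero Futaki invariant. More generally, a pair with $K_X+D\sim_\Q0$ is K-semistable at angle zero exactly when it is semi-log-canonical (slc) \cite{OS}. For small positive angles the semistable pairs have a projective moduli space \cite{ADL,LXZ}. Its points are S-equivalence classes: two pairs are identified when they have a common degeneration. One would like to know the moduli space at angle zero. It should also be the wall between K-moduli and KSBA moduli.

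Ascher, Bejleri, Blum, DeVleming, Inchiostro, Liu and Wang \cite{A+} constructed the stack of these pairs, which they call boundary polarized Calabi--Yau pairs. They obtained a projective moduli space of S-equivalence classes for plane curves, and Blum and Liu \cite{BL} did so for surface pairs in general. In higher dimensions, \cite[\S1.4]{A+} announces that no such space exists for degenerations of cones over abelian surfaces, and asks for geometric conditions under which it does exist. Blum and Liu \cite[\S1.4]{BL} expect a projective moduli space with ample Hodge bundle for some coarser equivalence relation, which they do not specify. The b-semiampleness theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} (see also \cite{HLS}) now supplies the projective variety, but it does not say which pairs are identified. We answer this in every dimension.

The \emph{source} of a pair is a minimal log canonical center on a dlt model. It is a klt Calabi--Yau pair $(Z,B_Z)$, defined up to crepant birational equivalence. A \emph{twist} is a family of pairs assembled from line bundles on a fixed source, in which these line bundles move in $\Pic^0(Z)$. Precise definitions are in Section 2.

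\begin{thm}\label{main}
Let $\N$ be the normalization of an irreducible closed substack of the stack of boundary polarized Calabi--Yau pairs. Assume that $\N$ has a dense open substack $\U$ with a projective good moduli space. Then the Hodge bundle $\lambda$ defines a surjective morphism
$$\phi:\N\to M=\Proj\bigoplus_m H^0(\N,\lambda^m)$$
onto a normal projective variety, with the following properties.
\begin{enumerate}
\item Two points have the same image if and only if they are joined by a finite chain of test configurations and twists in $\N$.
\item All pairs in a fiber of $\phi$ have the same source $(Z,B_Z)$.
\item If $H^1(Z,\O_Z)=0$, the fiber is a single S-equivalence class.
\end{enumerate}
\end{thm}

Thus irregularity of the source is the only obstruction to a projective moduli space of S-equivalence classes on $\N$.

Let $X$ be a Fano manifold and $H\in|-lK_X|$ a smooth divisor. Then $(X,\frac1lH)$ is K-stable at small angles \cite{Be,OS}, and the K-moduli space is independent of the small angle \cite{ADL}. For $l\geq2$ there is also a projective KSBA moduli space \cite{KX}. Either one can serve as $\U$, and $M$ does not depend on $\U$. This gives the following.

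\begin{cor}\label{wall}
For each irreducible family of such pairs, Theorem \ref{main} applies to the normalization of its closure. The normalized K-moduli space at small angles maps onto $M$, and so does the normalized KSBA moduli space if $l\geq2$. If all sources that occur have irregularity zero, then $M$ parametrizes S-equivalence classes.
\end{cor}

The main step is a structure theorem. A \emph{standard pair} is glued from varieties with a torus action whose coordinate rings are given by an explicit formula on the source.

\begin{thm}\label{structure}
Every boundary polarized Calabi--Yau pair degenerates, through finitely many test configurations, to a standard pair.
\end{thm}

For a smooth pair this is achieved by the deformation to the normal cone used in \cite{Su}. For surfaces whose source is a point it corresponds to the toric degenerations of \cite{BL}, and the plan of reaching the moduli space through such degenerations comes from that paper. Our last result shows that twists are needed already for the most classical smooth pairs.

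\begin{thm}\label{example}
Let $n\geq3$, and let $\N$ be the normalized closure of the pairs $(\P^n,D)$ with $D$ smooth of degree $n+1$. Every morphism from $\N$ to an algebraic space locally of finite type identifies two pairs that are not S-equivalent.
\end{thm}

The mechanism, a modulus in $\Pic^0$ that is lost at a deeper degeneration, is presumably also the one behind the example announced in \cite{A+}. There the general member is not klt.

To prove Theorem \ref{structure} we raise the dimension of the torus orbits one step at a time. On a normal variety a single log canonical place does this. On a non-normal variety the degenerations of the components must agree along the double locus, and monodromy may prevent a consistent choice of place. We get around this by minimizing over a whole set of places, with a penalty that depends on the torus weight. We work with normalized stacks throughout, and do not address whether $M$ descends to the non-normal closure.

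\section{Degenerations of pairs}

The ground field $k$ is algebraically closed of characteristic zero. Stacks are over $\C$.

\begin{defi}
A \emph{pair} $(X,D)$ is a connected projective slc pair with $K_X+D\sim_\Q0$ and $D$ an effective ample $\Q$-divisor. A \emph{family} $\pi:(\X,\D)\to S$ is a projective locally stable family with $\D$ relatively ample and $K_{\X/S}+\D\sim_\Q\pi^*\lambda$. Here $\lambda$ is the \emph{Hodge bundle}. A \emph{test configuration} is a $\G$-equivariant family over $\A^1$, and its fiber over $1$ is said to \emph{degenerate} to its fiber over $0$. \emph{S-equivalence} is the equivalence relation generated by degenerations.
\end{defi}

Families with fixed numerical invariants form an algebraic stack $\M$, locally of finite type. By \cite[Theorem 1.1]{A+}, the following hold over a discrete valuation ring $R$ essentially of finite type, with uniformizer $\varpi$.
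\begin{itemize}
\item[(M1)] A family over the generic point extends over $R$ after a finite base change.
\item[(M2)] A test configuration of the generic fiber of a family extends over $R$.
\item[(M3)] Two families with the same generic fiber come from one family over $[\operatorname{Spec}(R[s,t]/(st-\varpi))/\G]$. In particular their closed fibers are S-equivalent.
\end{itemize}
All the bases here are normal, so (M1)--(M3) also hold for a stack $\N$ finite over $\M$. Test configurations and S-equivalence in $\N$ refer to morphisms $[\A^1/\G]\to\N$. We also use from \cite[\S\S6, 8]{A+} that S-equivalent pairs have a common degeneration and the same source.

A \emph{component} of $(X,D)$ is a component $Y$ of the normalization. It carries the boundary $B$, the sum of $D$ and the conductor. The pair is determined by its components and the gluing involution $\iota$ of the normalized conductor \cite[5.3]{Ko}. For divisible $m$ put
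$$R_m(Y)=\{f\in k(Y):\dv f+mD\geq0\},\qquad \O(Y)=\bigcup_mR_m(Y).$$
So $\O(Y)$ denotes the coordinate ring of the affine variety $Y\setminus D$.

We need three facts about the moduli part of an lc-trivial fibration with effective generic boundary. First, it depends only on the crepant birational class of the generic fiber, and it commutes with base change \cite[\S3]{Am}. For a component of a family it equals $\lambda$, since the discriminant vanishes. Second, it is b-semiample \cite{BFMT}. Third, over a projective curve with klt generic fiber, it has degree zero only if the generic fiber becomes constant after a finite base change \cite[Theorem 3.3]{Am}.

\medskip
Now let a torus $T$ with character lattice $\Lambda$ act on $(X,D)$. For a component $Y$ write $\O(Y)=\bigoplus\O(Y)_\chi$ and $R_m(Y)=\bigoplus R_{m,\chi}(Y)$. The weights span a cone $\sigma_Y\subset\Lambda_\R$ and a lattice $\Lambda_Y$. The \emph{rank} $r$ of $Y$ is the rank of $\Lambda_Y$, which is the dimension of a general orbit. Put $k(Z)=k(Y)^T$. Choosing rational functions $e^\chi$ of weight $\chi\in\Lambda_Y$, multiplicatively in $\chi$, makes $Y$ birational to $Z\times\G^r$. Each $\xi\in\operatorname{Hom}(\Lambda_Y,\R)$ defines a \emph{toric valuation}, which is trivial on $k(Z)$ and has value $\xi(\chi)$ on $e^\chi$.

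Let $\Omega_Y$ be an $N$-canonical form with divisor $-NB$. It has some weight $\psi$, and the toric valuation $\xi$ has log discrepancy $\xi(\psi)/N$. This is nonnegative for all $\xi$, so $\psi=0$. Hence
\begin{equation}\label{form}
\Omega_Y=\Omega_Z\otimes(d\log e^{\chi_1}\wedge\dots\wedge d\log e^{\chi_r})^{\otimes N},
\end{equation}
where the $\chi_i$ are a basis of $\Lambda_Y$ and $\Omega_Z$ is an $N$-canonical form on $k(Z)$. The form $\Omega_Z$ defines log discrepancies $A_Z\geq0$. Let $\LC(Z)$ be the set of its log canonical (lc) places, including the trivial valuation $0$. On a log resolution, $\LC(Z)$ is the cone complex of monomial valuations along the boundary components of coefficient one. We record three consequences.

\smallskip
(T1) For invariant $v$ we have $A_{Y,B}(v)=A_Z(v|_{k(Z)})$. The lc places of $(Y,B)$ are the invariant extensions of the elements of $\LC(Z)$. The invariant extensions of a given valuation form a torsor under $\operatorname{Hom}(\Lambda_Y,\R)$.

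\smallskip
(T2) If $E$ is an invariant prime divisor, then $k(E)^T$ is the residue field of $\ord_E|_{k(Z)}$. Indeed its elements are ratios of sections of equal degree and weight. So there are two kinds of conductor divisors. We call $E$ a \emph{wall} if $\ord_E$ is trivial on $k(Z)$, and then $E$ has rank $r-1$. Otherwise we call $E$ \emph{vertical}, and it has rank $r$. For a wall, $\ord_E$ is toric, and $\O(E)$ is the sum of the $\O(Y)_\chi$ over a facet of $\sigma_Y$. Taking residues in \eqref{form} shows that $E$ determines $k(Z)$ and $\LC(Z)$.

\smallskip
(T3) Suppose $\LC(Z)=\{0\}$. Then $(k(Z),\Omega_Z)$ is the source, being the residue of $(k(Y),\Omega_Y)$ at an lc place of maximal rank. Moreover the identity component of the automorphism group of $(Y,B,D)$ is the image of $T$. To see this, note that the group is linear because $D$ is ample. It contains no $\mathbb G_a$, because a $\mathbb G_a$-invariant form has a pole of order $2N$ at the end of a general orbit. So it is a torus. If it acted nontrivially on $k(Z)$, one of its toric valuations would give a nonzero element of $\LC(Z)$.

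\begin{defi}\label{standard}
A pair with a $T$-action is \emph{standard} if every component $Y$ has $\LC(Z)=\{0\}$, has a simplicial cone $\sigma_Y$, and is of the form
\begin{equation}\label{std}
Y=\Proj\bigoplus_{u\in\kappa\cap(\Z\oplus\Lambda_Y)}H^0\big(Z,\lfloor\mathfrak D(u)\rfloor+\mathfrak L(u)\big).
\end{equation}
Here $(Z,B_Z)$ is a $\Q$-factorial terminal model of the source and $\kappa$ is a rational polyhedral cone. The map $\mathfrak D$ is rational and piecewise linear, with values in divisors supported on $B_Z$. The map $\mathfrak L$ is a homomorphism from $\Z\oplus\Lambda_Y$ to the Weil divisors on $Z$. The boundary is given by \eqref{form}.

A \emph{twist} is a family over a smooth connected complex curve whose geometric generic fiber is standard, with $(Z,B_Z)$ defined over $\C$.
\end{defi}

Formula \eqref{std} is a special case of the description of torus actions by Altmann and Hausen \cite{AH}. Terminal models exist by \cite{BCHM}. The variety \eqref{std} depends on $\mathfrak L$ only through its class in $\Cl(Z)$. For $Z$ defined over $\C$ we have $\Cl(Z_k)=\Cl(Z)+\Pic^0(Z)(k)$, since $Z$ has rational singularities. So in a twist the data $Z,B_Z,\kappa,\mathfrak D$ are fixed, and $\mathfrak L=\mathfrak L_0+\eta$, where only $\eta:\Z\oplus\Lambda_Y\to\Pic^0(Z)$ moves.

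\section{Proof of the main theorem}

We use two lemmas whose proofs are applications of known techniques. They are given at the end of the section. The first extends the correspondence between lc places and test configurations in \cite{CZ} and \cite[\S4]{A+}.

\begin{lem}\label{tc}
On each component $Y$ let $F$ be the minimum of finitely many $\Z$-valued lc places, possibly trivial.
\begin{enumerate}
\item The Rees algebra $\bigoplus_{m,j}t^{-j}\{f\in R_m(Y):F(f)\geq j\}$ defines a $T$-equivariant test configuration $\Y$ of $(Y,B)$. For each component $E$ of $\Y_0$, the restriction of $\ord_E$ to $k(Y)$ is one of the given places.
\item Suppose that $\iota$ extends to the normalization of the closure of the conductor in $\bigsqcup\Y$. Then the $\Y$ glue to a $T$-equivariant test configuration of $(X,D)$. Its central fiber has the same normalization as $\bigsqcup\Y_0$.
\end{enumerate}
\end{lem}

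The closure of a conductor divisor is given by the Rees algebra of the quotient filtration on its coordinate ring. This is how we check the hypothesis of (2).

\begin{lem}\label{hodge}
For a family over a smooth projective complex curve, $\deg\lambda=0$ if and only if the source of the geometric generic fiber is defined over $\C$. In that case it is the source of every fiber.
\end{lem}

We begin with the simplest degenerations. Let $\Sigma$ be a complete projective fan in $\Lambda_\R$ such that every $\sigma_Y$ is a union of cones of $\Sigma$. Choose integral linear forms $\xi_j$ so that the domains of linearity of $\min_j\xi_j$ are the maximal cones of $\Sigma$. Regard the $\xi_j$ as toric valuations on every component. The resulting filtration depends only on the weight, so it is compatible with $\iota$. Lemma \ref{tc} gives a degeneration, which we call the \emph{cut} along $\Sigma$. Its components are
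$$\Proj\bigoplus_m\bigoplus_{\chi\in\sigma}R_{m,\chi}(Y),$$
where $\sigma\in\Sigma$ runs over the cones of full dimension in $\sigma_Y$. Each has the same function field, form and rank as $Y$.

\begin{lem}\label{cut}
There are a cut along a simplicial fan $\Sigma$, a degree $u_0=(m_0,0)$, and degrees $u_\rho=(m_\rho,\chi_\rho)$ with $\chi_\rho$ on the ray $\rho$ of $\Sigma$, with the following property. For each component $Y$ of the cut, the rays of $\sigma_Y$ can be numbered $1,\dots,r$ so that the spaces $V_i=R_{u_i}(Y)$ satisfy:
\begin{itemize}
\item[(a)] $\O(Y)$ is integral over $k[V_0,\dots,V_r]$;
\item[(b)] the fields $k_i$ generated by ratios of elements of $V_i$ satisfy $k_0\subset k_1\subset\dots\subset k_r=k(Z)$.
\end{itemize}
\end{lem}

\begin{proof}
Choose homogeneous generators $f_l$ of the rings of the original components. Choose a rational hyperplane arrangement with strictly convex chambers, such that every cone spanned by weights of some of the $f_l$ is a union of its cones. Let $\Sigma$ be the barycentric subdivision of this fan. It is projective and simplicial. Let $\sigma$ be the cone of a new component $Y$. Take the $\chi_\rho$ divisible and the degrees $m_0,m_\rho$ large. Then $V_0$ generates $\O(Y)_0$, and $V_i$ generates $\bigoplus_j\O(Y)_{j\chi_i}$ over $\O(Y)_0$. Also $k_i$ is the field of all ratios of elements of equal weight $j\chi_i$.

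Let $f^a$ be a monomial of nonzero weight $\chi\in\sigma$, and let $\rho$ be a ray of the smallest face containing $\chi$. That face lies in the cone spanned by the weights of the generators occurring in $f^a$. So some monomial $f^b$ in those generators has nonzero weight on $\rho$. For large $j$, the quotient $f^{ja}/f^b$ is a monomial with weight in $\sigma$. Thus the ideal generated by $V_1,\dots,V_r$ has radical $\bigoplus_{\chi\neq0}\O(Y)_\chi$. The graded Nakayama lemma gives (a).

The rays of $\sigma$ are interior to the members of a flag of cones of the arrangement. Number them accordingly. Then $j\chi_{i+1}-\chi_i$ lies in the original weight cone for large $j$. So any ratio defining $k_i$ can be rewritten with numerator and denominator of weight a multiple of $\chi_{i+1}$. The same applies to any element of $k(Z)$ and the interior weight $\chi_r$. This gives (b).
\end{proof}

The next proposition is the heart of the proof.

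\begin{prop}\label{raise}
Suppose that all components of $(X,D)$ have rank $r$ and satisfy $\LC(Z)\neq\{0\}$. Then, after a cut, there is a $T$-equivariant degeneration all of whose components have rank $r+1$ for $T\times\G$.
\end{prop}

\begin{proof}
Make the cut of Lemma \ref{cut}. Fix a component $Y$, and let $Q_i$ be the image of the rational map defined on $Z$ by $V_i$. Call an index $i\in\{0,\dots,r\}$ \emph{active} if every nonzero $w\in\LC(Z)$ is nontrivial on $k_i$. By (b), the active indices are $p,p+1,\dots,r$ for some $p\leq r$. For active $i$, the nonzero lc places have finitely many centers on $Q_i$, all of them proper subvarieties. Let $J_i$ be the ideal of their union. Then $w(J_i)>0$ for all $w\neq0$.

Take a smooth projective model $Z'$ on which the maps to the $Q_i$ are morphisms, and let $H_i$ be the pull-backs of the hyperplane bundles. We may assume that the $J_i$ are principal on $Z'$. We may also assume that their divisors, the divisor of the section $1\in V_0$ of $H_0$, and the divisor of $\Omega_Z$ together have simple normal crossings.

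Let $f\in\O(Y)_\chi$ be nonzero. After replacing $f$ by a power, $\chi=\sum_{i\geq1}a_i\chi_i$ with integers $a_i\geq0$. By (a), $f$ is a section of $a_0H_0+\sum_{i\geq1}a_iH_i$ for large $a_0$. Let $\Gamma_f\geq0$ be the divisor of this section. If $v$ is an invariant extension of $w$, then
\begin{equation}\label{value}
v(f)=w(\Gamma_f)+a_0\,w(V_0)+\sum_{i\geq1}a_i\,v(V_i).
\end{equation}
Here the value of a valuation on a vector space is its minimum there. Note that $w(V_0)\leq0$, since $1\in V_0$.

Fix a large integer $K$, the same for all components. We define a set $P\subset\LC(Z)$ and functions $b_1,\dots,b_r$ on it.
\begin{itemize}
\item If $p>0$, let $P=\{w:w(V_0)=0\}$. Put $b_i=0$ for $i<p$, and
$$b_i(w)=K\big(1-\min\{w(J_i),1\}\big)\quad\text{for }i\geq p.$$
\item If $p=0$, put all $b_i=0$. Let $P=\{w:w(J_0)=1,\ w(V_0)=0\}$ if this set is nonempty, and $P=\{w:w(J_0)=1\}$ otherwise.
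\end{itemize}
By (T1), each $w\in P$ has a unique invariant extension $v_w$ with $v_w(V_i)=b_i(w)$ for $i\geq1$, and $v_w$ is an lc place. Set
$$F(f)=\inf_{w\in P}v_w(f).$$

\emph{Step 1: $F$ is a finite minimum.} The functions $w(J_i)$ and $w(V_0)$ are linear on the cones of $\LC(Z)$. So $P$ is a finite union of rational polyhedra containing no lines, on each of which the $b_i$ are affine. On each polyhedron $w(\Gamma_f)$ is concave, and hence so is $v_w(f)$. If $p=0$ then $P$ is compact. If $p>0$ then $v_w(f)\geq0$ by \eqref{value}. In both cases the infimum is attained at a vertex. The vertices are finite in number, rational, and independent of $f$.

\emph{Step 2: the vertex $w=0$ is not needed.} It occurs only when $p>0$, and it contributes $v_0(f)=K\sum_{i\geq p}a_i$. Since $p-1$ is not active, some nonzero lc place is trivial on $k_{p-1}$. So some boundary divisor $G\subset Z'$ of coefficient one dominates $Q_{p-1}$. Let $w_*=c\ord_G$, with $c$ an integer so large that $w_*(J_i)\geq1$ for all active $i$. Then $w_*\in P$ and all $b_i(w_*)$ vanish.

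Put $d=\dim Q_{p-1}$, choose an ample divisor $A$ on $Z'$, and consider the curve class $\gamma=H_{p-1}^d\cdot A^{\dim Z-1-d}$. It is nonnegative on effective divisors, and $G\cdot\gamma>0$. By (b), $H_i\cdot\gamma=0$ for $i<p$. Therefore
$$v_{w_*}(f)=c\ord_G\Gamma_f\leq c\,\frac{\Gamma_f\cdot\gamma}{G\cdot\gamma}\leq C\sum_{i\geq p}a_i,$$
with $C$ independent of $f$ and $K$. For $K\geq C$ we may thus replace $0$ by $w_*$. So $F$ is the minimum of finitely many rational lc places, all nontrivial on $k(Z)$. Multiplying by one integer for all components, we may assume that they are $\Z$-valued.

\emph{Step 3: the filtrations agree along the conductor.} All components have the same rank. So by (T2), $\iota$ takes walls to walls and vertical divisors to vertical divisors.

Let $E\subset Y$ be a wall. The quotient filtration on $\O(E)$ is the restriction of $F$ to the weights of a facet of $\sigma_Y$. For such weights, \eqref{value} involves only $k(Z)$, $\LC(Z)$, $V_0$, and the $V_i$ belonging to the rays of that facet. These data are determined by $E$. They in turn determine $P$, whether each of these indices is active, and the corresponding $J_i$ and $b_i$. So $\iota$ preserves the quotient filtration.

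Let $E\subset Y$ be vertical. Since $E$ is not a component of $D$, we have $\ord_E(V_0)=0$. If $V_i$ vanished on $E$ for some $i\geq1$, then by (a) the weights of $E$ would lie in a facet of $\sigma_Y$. This is impossible, because $E$ has rank $r$. So $\ord_E(V_i)=0$ for all $i$. It follows that a positive multiple of $\ord_E$ is one of the $v_w$: a large multiple if $p>0$, and the multiple with $w(J_0)=1$ if $p=0$. In particular, if $p=0$ then the first definition of $P$ applies. So $w(V_0)=0$ on $P$ in both cases, and $F\geq0$. Also $F(f)=0$ whenever $f|_E\neq0$. The quotient filtration on $E$ is therefore trivial. The same holds on the divisor glued to $E$.

Lemma \ref{tc} now gives a test configuration. Apply (T2) to a component of its central fiber, viewed as a divisor in $\Y$. Its field of $T\times\G$-invariants is the residue field of a nontrivial divisorial valuation of $k(Z)$. This has transcendence degree $\dim Z-1$, so the rank is $r+1$.
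\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Suppose that all components have the same rank and that one of them has $\LC(Z)=\{0\}$. That component has no vertical conductor divisor. By (T2), its neighbors also have $\LC(Z)=\{0\}$. Since $X$ is connected in codimension one, so do all components. We can therefore start from the trivial torus and apply Proposition \ref{raise} repeatedly. After at most $\dim X$ steps, every component has $\LC(Z)=\{0\}$.

Let $Y$ be such a component, and let $(Z,B_Z)$ be any $\Q$-factorial terminal model of the source. A function $ge^\chi$ with $g\in k(Z)$ lies in $R_m(Y)$ if and only if
$$\ord_E(g)+\ord_E(e^\chi)+m\,d_E\geq0$$
for all invariant prime divisors $E$, where $d_E$ is the coefficient of $E$ in $D$. The divisors with $\ord_E$ toric cut out a rational polyhedral cone of pairs $(m,\chi)$.

For any other $E$, write $\ord_E|_{k(Z)}=\mu\ord_G$ with $\mu$ a positive integer. By (T1), $\mu A_Z(G)=A_{Y,B}(E)\leq1$. As $(Z,B_Z)$ is terminal, $G$ is a prime divisor on $Z$. If $G\not\subset\Supp B_Z$, then $\mu=1$ and $d_E=0$. So the conditions over such a $G$ read
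$$\ord_Gg+\ell_G(\chi)\geq0,\qquad \ell_G(\chi)=\min_E\ord_E(e^\chi).$$
Here $\ell_G$ is a minimum of finitely many integral linear forms, and it is zero for almost all $G$.

Finitely many prime divisors $G$ of $Z$ may have no $E$ over them. For each of these, choose a $\Z$-valued invariant extension $v$ of $\ord_G$ and an integer $c\geq v(D)$. We add the condition $\ord_Gg+v(e^\chi)+cm\geq0$. It holds automatically on $R_m(Y)$, and it is linear and integral in $(m,\chi)$.

Now cut along a simplicial fan on whose cones all the $\ell_G$ are linear. Collect the conditions over $\Supp B_Z$ into $\mathfrak D$ and the others into $\mathfrak L$. Each new component then has the form \eqref{std}.
\end{proof}

Next we apply Theorem \ref{structure} to families. Let $\N$ be finite over $\M$.

\begin{prop}\label{curve}
Let $C\to\N$ be a morphism from a smooth projective curve with $\deg\lambda=0$. After a finite base change, the family degenerates to a twist through finitely many families of test configurations over $C$. If the source has $H^1(Z,\O_Z)=0$, then all points of $C$ are S-equivalent in $\N$.
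\end{prop}

\begin{proof}
Let $k$ be the algebraic closure of $\C(C)$. By Lemma \ref{hodge}, the source of the generic fiber is defined over $\C$. Apply Theorem \ref{structure} over $k$, using a complex model of the source. The test configurations are defined over a finite cover of $C$. They lift to $\N$ because $\N\to\M$ is finite, and they extend over the whole curve by (M2). The last family is a twist.

Now assume $H^1(Z,\O_Z)=0$, and let $X$ be the geometric generic fiber of this twist. We claim that $X$ is defined over $\C$. Since $\Pic^0(Z)=0$, each component $Y$ is defined over $\C$, together with its $T$-action. By \eqref{form} so is $B$, and hence so are $D$ and the conductor. It remains to treat $\iota$.

Every conductor divisor is a wall. Suppose that $\iota$ takes $E\subset Y$ to $E'\subset Y'$. By (T3) applied to $E$, the equivariant isomorphisms of pairs $E\to E'$ form a complex variety whose connected components are $T$-orbits. So $\iota|_E=\iota_E\circ g_E$, with $\iota_E$ defined over $\C$ and $g_E\in T(k)$.

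Fix a ray $\rho$. Form a graph whose vertices are the components with $\rho$ as a ray of their cone. Its edges are the glued walls whose cone contains $\rho$. The section ring of each component is finite over that of $X$. So for a suitable $u=(m,\chi_\rho)$ there is a section $s$ on $X$ of degree and weight $u$ that is nonzero on every vertex of the graph. Along an edge $e$, the involution induces an isomorphism $R_u(Y)\to R_u(Y')$. It is the product of a linear map defined over $\C$ and a scalar $c_e=\chi_\rho(g_E)^{\pm1}$.

The composite around any loop fixes the restriction of $s$. So the product of the $c_e$ around the loop is the inverse of an eigenvalue of a complex matrix, and it lies in $\C^*$. Hence there are $b_{Y,\rho}\in k^*$ with
$$c_e\equiv b_{Y',\rho}/b_{Y,\rho}\pmod{\C^*}.$$
Since $\sigma_Y$ is simplicial, some element of $T(k)$ has character values $b_{Y,\rho}$ on all the rays of $\sigma_Y$. Change the complex model of each $Y$ by this element or its inverse, so that all $c_e$ lie in $\C^*$. The characters $\chi_\rho$ of a wall $E$ span a subgroup of finite index in its weight lattice. So the action of $g_E$ on $E$ is now defined over $\C$. Thus $\iota$ is defined over $\C$, which proves the claim.

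The twist is therefore generically constant after a finite base change, in $\M$ and hence in $\N$. Comparing it with the constant family by (M3), we see that all its fibers are S-equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\U\to W$ be the good moduli space. It is universally closed, and $W$ is normal. By the argument for \eqref{form}, the identity component of every stabilizer acts trivially on $\lambda$. So a power of $\lambda$ descends to $W$ \cite[Theorem 10.3]{Al}.

Choose a finite extension of $\C(W)$ over which the generic point lifts to $\U$ and the pair has a geometrically irreducible component. This component defines an lc-trivial fibration. Its moduli part is the pull-back of $\lambda$. Indeed, this can be checked at each divisorial valuation after a finite extension, and there the family extends in $\U$. By \cite{BFMT} the pull-back is semiample. Since $W$ is normal, $\lambda$ is semiample on $W$. Let $W\to M$ be the associated morphism with connected fibers.

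Consider a discrete valuation ring mapping to $\N$, with generic point in $\U$. After a finite extension, its generic fiber has a second extension that lies in $\U$. On the stack in (M3) the bundle $\lambda$ has weight zero at the closed point, so it is trivial. Hence a section of $\lambda^m$ over $\U$ has the same order on the two extensions.

Apply this first at the codimension one points of an atlas. It shows that $H^0(\N,\lambda^m)=H^0(\U,\lambda^m)$. Then apply it to curves through an arbitrary point. It shows that $\lambda$ is semiample on $\N$, which defines $\phi$. It also shows that every point of $\N$ is S-equivalent to a point of $\U$.

The map $\phi$ is constant on test configurations. A twist extends over a complete curve by (M1), and there $\deg\lambda=0$ by Lemma \ref{hodge}. So $\phi$ is constant on twists as well.

Conversely, suppose $\phi(x)=\phi(x')$. We may assume that $x,x'\in\U$. Their images in $W$ are equal or are joined by a chain of curves of $\lambda$-degree zero. After finite covers, these curves lift to $\U$. Points of $\U$ with the same image in $W$ degenerate to a common closed point \cite[Lemma 3.24]{AHH}. Proposition \ref{curve} now gives (1). The source is constant along the chain by Lemma \ref{hodge}, which gives (2). The last assertion of Proposition \ref{curve} gives (3).
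\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{tc}]
Extend each given place $v_i$ to $k(Y)(t)$ by $\sum f_jt^j\mapsto\min_j(v_i(f_j)+j)$. These extensions are lc places of $(Y\times\A^1,B\times\A^1+Y\times0)$. Take a $\Q$-factorial dlt modification $\Y'$ on which they appear as divisors $E_i$. The $E_i$ have multiplicity one in $\Y'_0$. Let $G$ be the sum of the other components of $\Y'_0$. Let $B'$ and $\Gamma$ be the parts of the boundary and of the pull-back of $D\times\A^1$ that dominate $\A^1$.

Each divisorial valuation is bounded in absolute value by a multiple of $m$ on $R_m(Y)\setminus0$. So for all large $c$ the conditions along $G$ are redundant, and the Rees algebra is the section ring of $\Gamma+cG$.

The divisor $\Gamma$ is semiample over $\G$, and all lc centers of $(\Y',B')$ dominate $\A^1$. So there is an effective $H\sim_\Q\Gamma+cG$ containing no lc center of $(\Y',B')$. For small $\epsilon>0$ the pair $(\Y',B'+\epsilon H)$ is dlt, and
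$$K_{\Y'}+B'+\epsilon H\sim_\Q\epsilon(\Gamma+cG)+(\Y'_0-\Y'_{0,\mathrm{red}}).$$
The last term is effective and supported on $G$. By \cite[Theorem 1.1]{HX}, a dlt pair has a good minimal model over the base if it has one over an open set that meets the images of all its lc centers. Hence the Rees algebra is finitely generated.

Its Proj $\Y$ is the ample model. This contracts $G$, because increasing $c$ only adds a fixed part. So $\Y_0$ is a reduced sum of some of the $E_i$, and the closure $\D$ of $D\times\G$ is ample. A birational contraction of a Calabi--Yau pair is crepant. So $\Y$, with its boundary and $\Y_0$, is lc and Calabi--Yau. The Rees algebra is graded by $\Lambda$ because the $v_i$ are invariant. This proves (1).

For (2) we use Koll\'ar's gluing theory, as in \cite{HX,A+}. The differents on the normalized conductor have no components over $0$, so the extended involution preserves them. The equivalence relation it generates is finite over $\G$. No lc center lies over $0$, so the relation is finite everywhere \cite[9.55]{Ko}. The demi-normal quotient $\X$ therefore exists \cite[5.33]{Ko}. By \cite[5.38]{Ko}, invariance of the different implies that the log canonical divisor of the quotient is $\Q$-Cartier. We apply this with and without $\D$. It follows that $\D$ is $\Q$-Cartier, hence ample, and that $(\X,\D+\X_0)$ is slc. The pluricanonical form of $X$ generates the corresponding sheaf on $\X$, as one checks in codimension one. The torus actions descend to the quotient.
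\end{proof}

\begin{proof}[Proof of Lemma \ref{hodge}]
Take a dlt modification of a component of the total space, and let $(S,B_S)$ be a minimal lc center. It dominates the curve $C$. After a finite base change we may assume that it has connected fibers. Its generic fiber is the generic source. By adjunction, $K_{S/C}+B_S$ is the pull-back of $\lambda$, and $(S,B_S+S_c)$ is lc for every $c\in C$. So the moduli part of $(S,B_S)\to C$ is $\lambda$. The first assertion follows from the facts on the moduli part recalled in Section 2.

Suppose that $\deg\lambda=0$. After a further base change, $(S,B_S)$ and $(Z,B_Z)\times C$ are locally stable Calabi--Yau models of the same generic fiber. They are therefore crepant birational, also after adding the fibers over $c$. The source over $c$ is invariant under crepant birational maps and under adjunction \cite[4.45]{Ko}. So the fiber over $c$ has source $(Z,B_Z)$.
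\end{proof}

\section{Hypersurfaces in projective space}

We prove Theorem \ref{example}. Use coordinates $x_0,x_1,y_0,y_1,z_1,\dots,z_{n-3}$ on $\P^n$, and write $z=\prod z_i$. Put
$$G=a(x_0^2y_0^2+x_1^2y_1^2)+b(x_0^2y_1^2+x_1^2y_0^2)+2c\,x_0x_1y_0y_1.$$
Our parameter space is the smooth surface
$$S=\{c^2=a^2+b^2+d^2,\ ab=sd^2\}\subset\P^3\times(\A^1\setminus\{\pm\tfrac12\}),$$
with coordinates $(a:b:c:d)$ and $s$. The fiber $S_s$ is a smooth curve of genus one for $s\neq0$. The fiber $S_0$ is a union of two conics meeting in two points.

For $d\neq0$ take the pair $(\P^n,\{zG=0\})$. The discriminant of $G$ with respect to $y$ is
$$4d^2\big(x_0^2x_1^2-s(x_0^4+x_1^4)\big).$$
So the curve $E=\{G=0\}\subset\P^1\times\P^1$ is smooth for $s\neq0$, with isomorphism class depending only on $s$. For $s=0$ it is a nodal cycle of rational curves. Blowing up $\{x=0\}$ and $\{y=0\}$ shows that the pair is lc. Its quotient by the torus that scales $x$, $y$ and the $z_i$ is $(\P^1\times\P^1,E)$. Thus its source is $E$ for $s\neq0$, and a point for $s=0$.

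We extend the family across $d=0$. There $(a:b:c)$ is $(0:1:\pm1)$ or $(1:0:\pm1)$. The substitutions $y_0\leftrightarrow y_1$ and $y_0\mapsto-y_0$ reduce us to $(0:1:-1)$. Set $b=1$ and $q=x_0y_1-x_1y_0$. The equations of $S$ give $G=q^2+d^2f$, where $f$ is regular in the parameters and
$$f|_{d=0}=s(x_0^2y_0^2+x_1^2y_1^2)-x_0x_1y_0y_1.$$
With a new variable $h$ of weight two, take
$$X=\{dh=q\}\subset\P(1^{n+1},2),\qquad D=\{z(h^2+f)=0\}.$$
For $d\neq0$ this is the previous pair. For $d=0$, use the small resolution $x_i=\alpha_i\beta_0$, $y_i=\alpha_i\beta_1$ of the cone $\{q=0\}$. The function $h^2+f$ becomes $h^2+\beta_0^2\beta_1^2g(\alpha)$, where $g$ is a binary quartic with at most double roots. Its log canonical threshold is $\frac12+\frac12=1$, so the pair is lc. We obtain a morphism $S\to\M$. It lifts to $\N$, because $S$ is normal and the lc hypersurfaces in $\P^n$ form a smooth open substack of the closure.

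Let $\psi$ be a morphism from $\N$ to an algebraic space locally of finite type. It is constant on S-equivalence classes. By Lemma \ref{hodge} and Proposition \ref{curve}, all points of $S_0$ are S-equivalent, so $\psi$ contracts $S_0$. Functions on the formal completion of $S$ along $S_0$ are power series in $s$. So the differential of $\psi$ along the fibers vanishes on this completion, and hence on $S$. Therefore $\psi$ contracts every $S_s$. It remains to show that, for $s\neq0$, the pairs over $S_s$ are not all S-equivalent.

Let $L_1,L_2$ be the two line bundles of degree two on $E$ given by the projections. The curve $E\subset\P^1\times\P^1$ is determined up to projective equivalence by the abstract curve $E$ and the class $L_1-L_2\in\Pic^0(E)$. The quadratic $SL_2\times SL_2$-invariant of forms of bidegree $(2,2)$ is nonzero at $q^2$. The two invariants of the discriminant quartic are not both zero for $d\neq0$, and they tend to zero with $d$. So some absolute invariant of $G$ is nonconstant on $S_s$. It follows that $L_1-L_2$ takes uncountably many values, even modulo automorphisms of $E$.

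For $d\neq0$, deform to the normal cone of $\{G=0\}$. The result is
$$X'=\{G=0\}\subset\P(1^{n+1},4),\qquad D'=\{zh'=0\},$$
where $h'$ is the new variable of weight four. The normalization $Y$ of $X'$ has an action of a torus of rank $n-1$, with quotient $E$ and $\LC(E)=\{0\}$. Its interior weight spaces are $H^0(E,iL_1+jL_2)$, where $(i,j)$ is the bidegree in $(x,y)$.

Any test configuration of $X'$ induces one of $Y$. The components of its central fiber restrict to lc places of $Y$, and these determine it because the boundary is ample. By (T1) they are toric. So each component of any degeneration of $X'$ is obtained by restricting the weights of $Y$ to a cone of full dimension. By (T3), such a component determines its torus. It therefore determines $E$ and the line bundles $iL_1+jL_2$ for the divisible weights interior to that cone. Hence it determines the subspace $\Q(L_1-L_2)\subset\Pic^0(E)\otimes\Q$, up to automorphisms of $E$.

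S-equivalent pairs have a common degeneration. So each S-equivalence class accounts for only countably many values of $L_1-L_2$. Thus $S_s$ meets uncountably many classes, and Theorem \ref{example} follows.

\end{document}
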